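\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\hw}{\mathrm{hw}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\lra}{\longrightarrow}
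\newcommand{\circled}[1]{\textcircled{\raisebox{-.9pt}{#1}}}

\title[Smooth sphere bundles]{On the fibre homotopy type of smooth sphere bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth sphere bundle over a finite complex is stably fibre homotopy equivalent to the sphere bundle of a vector bundle. We deduce this from a splitting theorem for the Hatcher--Waldhausen map, which at the prime $2$ exhibits $G/O$ as a retract of the stable space of smooth $h$-cobordisms on a disc.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}

A \emph{smooth sphere bundle} is a fibre bundle with fibre $S^d$ and structure group $\Diff(S^d)$. The basic examples are the unit sphere bundles of vector bundles. For $d \leq 3$ there are no others \cite{Hat83}, but in high dimensions there are many \cite{ABK72,FH78}. This paper is about whether the additional bundles give rise to additional stable spherical fibrations.

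Stable spherical fibrations are classified by the space $BG$, which sits in a fibre sequence
\[G/O \lra BO \overset{J}\lra BG \lra B(G/O),\]
and we call $\xi \in [B,BG]$ \emph{linear} if it lifts to $BO$. The question is then whether the stable spherical fibration underlying a smooth sphere bundle must be linear. For topological sphere bundles the answer is negative, already over $S^9$: the map $\pi_8(\mathrm{Top}) \to \pi_8(G)$ is onto, while $\pi_8(O) \to \pi_8(G)$ is not.

For smooth sphere bundles there are three easy cases. A bundle with a section is fibre homotopy equivalent to the one-point compactification of the vertical tangent bundle along that section, which deals with bases of dimension $\leq d$. If $d$ is even, then the same observation and the transfer \cite{BG75} show that the obstruction in $[B,B(G/O)]$ vanishes after inverting $2$. Finally, the answer is positive if the base is a sphere, by the equivalence of spaces $\Diff(S^d) \simeq O(d+1) \times \Diff_\partial(D^d)$ and the Alexander trick. So the map $B\Diff(S^d) \to B(G/O)$ is zero on homotopy groups, and these cannot decide the general case.

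We will approach the question through algebraic $K$-theory. Let $K(\bS) = A(*)$ be the $K$-theory of the sphere spectrum and $\Wh$ be the cofibre of the unit $\bS \to K(\bS)$. The space $\cH \coloneqq \Omega^{\infty+1}\Wh$ is the stable space of smooth $h$-cobordisms on a disc \cite{WJR13}. A stable spherical fibration $\xi$ is a family $\bS^\xi$ of spectra equivalent to $\bS$, so has a class in $K$-theory, and this defines a map
\[w \colon BG \overset{j}\lra \Omega^\infty K(\bS) \lra \Omega^\infty \Wh.\]
Waldhausen's rigid tube construction \cite[Section 3]{Wal82} gives a nullhomotopy of $w \circ J$, and hence the \emph{Hatcher--Waldhausen map}
\[\hw \colon G/O \lra \cH.\]
This map is a rational equivalence \cite{Bok84} and an isomorphism on $\pi_2$ \cite{BW87}. At the prime $2$, Rognes \cite{Rog02} proved that it is $8$-connected, and also constructed an $8$-connected map in the opposite direction. His results raise the question of whether $\hw$ is split injective at $2$, and the question about sphere bundles turns out to rest on this one.

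\subsection{Statement of results}

Our main theorem determines which stable spherical fibrations arise from smooth bundles. The fibres may have any dimension, and may have boundary.

\begin{atheorem}\label{thm:linear}
Let $B$ be a finite complex and $\xi \in [B,BG]$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\xi$ is linear,
\item $\xi$ underlies a smooth sphere bundle,
\item $\xi$ underlies a smooth bundle of compact manifolds which are homotopy equivalent to a sphere,
\item $w \circ \xi \colon B \to \Omega^\infty\Wh$ is nullhomotopic.
\end{enumerate}
\end{atheorem}

To state the splitting theorem, complete all spaces at a prime $p$. Let $W = BSO$ if $p=2$. If $p$ is odd, let $W$ be the Adams summand of $BSO$, that is, the factor carrying the homotopy groups in degrees divisible by $2p-2$ \cite{Ada69}. Let $Y$ be the homotopy fibre of $J \colon W \to BSG$. It comes with a map to $G/O$, which is an equivalence if $p=2$.

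\begin{atheorem}\label{thm:split}
After completion at any prime $p$, the composition
\[Y \lra G/O \overset{\hw}\lra \cH\]
has a left homotopy inverse. In particular, $\hw$ has a left homotopy inverse after completion at $2$.
\end{atheorem}

As $\cH$ is an $H$-space, it follows that $G/O$ is $2$-adically a direct factor of it. Theorem \ref{thm:linear} has the following consequence for characteristic classes, which applies for instance to the exotic class of Gitler and Stasheff \cite{GS65}.

\begin{acorollary}\label{cor:classes}
For every $d$, the map $B\Diff(S^d) \to B(G/O)$ is zero on reduced cohomology with coefficients in any field. A smooth sphere bundle over a finite complex with $w_1=w_2=0$ is orientable for real $K$-theory.
\end{acorollary}

\begin{remark}
At odd regular primes Rognes \cite{Rog03} showed that the suspended cokernel of $J$ spectrum is a summand of $\Wh$; see \cite{BM19} for the homotopy groups of $\Wh$ at general odd primes. For Theorem \ref{thm:linear} we need a splitting of the specific map $\hw$, at every prime. For odd $p$ we make no claim about the factor of $G/O$ complementary to $Y$, which plays no role for spherical fibrations.
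\end{remark}

\begin{remark}
Abouzaid, \'Alvarez-Gavela, Courte, and Kragh \cite{AACK25} have used Waldhausen's space of tubes to show that the normal invariant of a closed exact Lagrangian in a cotangent bundle is $2$-torsion. We expect that the case $p=2$ of Theorem \ref{thm:split} implies that this invariant vanishes. That would require a comparison with their models, which we have not carried out, so we do not claim it here.
\end{remark}

\subsection{Outline of the proof}

\subsubsection{Step \circled{1}: from bundles to retractions}
The index theorem of Dwyer, Weiss, and Williams shows that $w \circ \xi$ is null for a smooth bundle. Comparing this nullhomotopy with that of $w \circ J$ gives a map to $\cH$ from the total space of the bundle of vector bundle reductions of $\xi$. A left inverse as in Theorem \ref{thm:split} turns this map into a trivialisation.

\subsubsection{Step \circled{2}: a logarithm}
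Using the circle-equivariant Dennis trace we construct a map $\ell \colon SG \to Q_0S^0$ which factors through $\cH$. By the Segal conjecture it induces an operation on the Burnside ring of each finite $p$-group, and we calculate this operation exactly. It is a $p$-adic logarithm followed by a triangular matrix indexed by subgroups, whose diagonal entry at a subgroup with $n \geq 1$ minimal generators is $1-p^{n-1}$.

\subsubsection{Step \circled{3}: the cokernel of $J$}
The homotopy groups of $Y$ are the sum of those of $W$ and those of the cokernel of $J$ space $C$. Maps from the classifying space of a $p$-group to $C$ are detected on non-cyclic subgroups, where the diagonal entries above are units. From this we deduce that $\ell$ induces a self-equivalence of $C$.

\subsubsection{Step \circled{4}: the $K$-theory factor}
A self-map of $W$ is an equivalence as soon as it is one on the bottom cohomology group. This reduces the remaining factor to a single degree. There we use the work of Rognes if $p=2$, and the formula of Step \circled{2} if $p$ is odd.

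\section{Background on the cokernel of $J$ and Burnside rings}

Here we fix notation and state the classical results that we shall use.

\begin{convention}
Until Section \ref{sec:proofs} we fix a prime $p$. Unless we say otherwise, all spectra and all infinite loop spaces occurring as targets are $p$-completed. In particular, $\pi^*(-)$ is the cohomology theory represented by the $p$-complete sphere. We identify $SG$ with the component $Q_1S^0$ of $\Omega^\infty\bS$. We write $\bT$ for the circle group and $C_m \leq \bT$ for its subgroup of order $m$, with generator $c = e^{2\pi i/m}$. The letter $H$ always denotes a finite $p$-group.
\end{convention}

\subsection{The cokernel of $J$}

Let $k=3$ if $p=2$, and let $k$ generate $(\bZ/p^2)^\times$ if $p$ is odd. The following theorem rests on the Adams conjecture. See \cite[Chapters V and VIII]{May77} and \cite[Chapter 5]{MM79}, and \cite{HS78} for the statement about $K$-homology.

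\begin{theorem}\label{thm:cokJ}
There are fibre sequences of $H$-spaces and $H$-maps
\[C \lra SG \lra J_\otimes \qquad\text{and}\qquad J_\otimes \lra BO_\otimes \xrightarrow{\psi^k/1} B\mathrm{Spin}_\otimes\]
with the following properties:
\begin{enumerate}[(i)]
\item The composition $SG \to BO_\otimes$ is induced by the unit $\bS \to KO$.
\item The space $C$ is $(2p-2)$-connected, has finite homotopy groups, and satisfies $\widetilde{K}_*(C;\bF_p)=0$.
\item There is a lift $\gamma \colon BSO \to G/O$ of $\psi^k-1 \colon BSO \to BSO$ which, together with $C \to SG \to G/O$, gives an equivalence $BSO \times C \to G/O$.
\end{enumerate}
\end{theorem}

By (iii), $C$ is a retract of $G/O$ and hence of $SG$. We record three further consequences.

\begin{lemma}\label{lem:C}\
\begin{enumerate}[(i)]
\item Every map from $C$ to $W$ or to $J_\otimes$ is nullhomotopic.
\item There is a map $W \to Y$ which, together with $C \to SG \to Y$, induces an isomorphism $\pi_*(W) \oplus \pi_*(C) \to \pi_*(Y)$.
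\item The images of $H_*(BH;\bF_p)$ under all maps $BH \to C$, for all finite $p$-groups $H$, span $H_*(C;\bF_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reduced $p$-adic complex $K$-theory of $C$ vanishes, and so does its real $K$-theory, because $KU \simeq KO/\eta$ and $\eta$ is nilpotent. As $C$ is simply-connected, all maps from $C$ to $BO$, $BSO$, or $\mathrm{Spin}$ are therefore null. This gives (i).

For $p=2$, part (ii) is Theorem \ref{thm:cokJ} (iii). For odd $p$ write $BSO \simeq W \times W^\perp$. The map $\psi^k-1$ respects this splitting and is an equivalence on $W^\perp$. Thus in the fibre sequence $Y \to G/O \to W^\perp$ the second map is surjective on homotopy groups, with kernel $\gamma_*\pi_*(W) \oplus \pi_*(C)$, and $\gamma|_W$ lifts to $Y$.

The analogue of (iii) for $SG$ follows from the Barratt--Priddy--Quillen theorem \cite{BP72}, as the homology of a symmetric group is a quotient of that of a Sylow $p$-subgroup. It passes to the retract $C$.
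\end{proof}

\subsection{Burnside rings}\label{sec:burnside}

Let $\widehat{A}(H)$ be the Burnside ring of $H$ tensored with $\bZ_p$. For $K \leq H$, counting $K$-fixed points defines a ring homomorphism $x \mapsto x_K$ to $\bZ_p$, called the \emph{mark} at $K$. The marks embed $\widehat{A}(H)$ as a finite index subring of $\prod_{(K)} \bZ_p$, the product over conjugacy classes of subgroups, and they satisfy $x_K \equiv x_1 \pmod p$ \cite[Chapter 1]{tD79}.

We use three forms of the Segal conjecture. The first two are Carlsson's theorem \cite{Car84}, combined with the description of equivariant stable stems as the $K$-groups of finite $H$-sets \cite{Seg71}. The third is due to May, Snaith, and Zelewski \cite{MSZ89}. We write $\sigma \in \pi^1(S^1)$ for the suspension class.

\begin{enumerate}[(S1)]
\item\label{S1} There is a ring isomorphism $\pi^0(BH) \cong \widehat{A}(H)$. It identifies $[BH,SG]$ with the multiplicative group $\{x \in \widehat{A}(H) \mid x_1=1\}$, which is a finitely generated $\bZ_p$-module.

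\item\label{S2} A finite $H$-set $X$ with an automorphism $f$ defines a finite covering of $S^1 \times BH$, whose class in cohomotopy we write as $[X] + \sigma \cdot [X,f]$. The elements $[X,f]$ induce an isomorphism
\[\big(\operatorname*{colim}_X \mathrm{Aut}_H(X)^{\mathrm{ab}}\big) \otimes \bZ_p \overset{\cong}\lra \pi^{-1}(BH).\]

\item\label{S3} The group $\widehat{A}(H,\bT) \coloneqq [\Sigma^\infty BH_+, \Sigma^\infty B\bT_+]$ is the free $\bZ_p$-module on the conjugacy classes of pairs $(K_0,\chi_0)$ with $K_0 \leq H$ and $\chi_0 \colon K_0 \to \bT$ a homomorphism. Such a pair corresponds to the transfer to $BK_0$ followed by $B\chi_0$.
\end{enumerate}

For $K \leq H$ and $\chi \colon K \to \bT$, define a homomorphism $n_{K,\chi} \colon \widehat{A}(H,\bT) \to \bZ_p$ by
\[n_{K,\chi}(K_0,\chi_0) \coloneqq \#\{hK_0 \in (H/K_0)^K \mid \chi(z) = \chi_0(h^{-1}zh) \text{ for all } z \in K\}.\]
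The map $B\bT \to *$ induces $\varepsilon \colon \widehat{A}(H,\bT) \to \widehat{A}(H)$, which sends $(K_0,\chi_0)$ to $H/K_0$. Hence
\begin{equation}\label{eq:sum}
\varepsilon(y)_K = \sum_{\chi \colon K \to \bT} n_{K,\chi}(y).
\end{equation}

\subsection{Circle transfers}\label{sec:transfers}

A principal circle bundle has a transfer of degree $-1$ in any cohomology theory $E$, formed using the invariant framing of its fibres. Let $m$ be a power of $p$ and $\Pi \coloneqq H \times C_m$. We shall use the principal $\bT/C_m$-bundle
\[\pi \colon B\Pi \lra BH \times B\bT.\]
Its action map $\alpha \colon S^1 \times B\Pi \to B\Pi$ is induced by the homomorphism $(i,z) \mapsto c^iz$. Define $d \colon E^*(B\Pi) \to E^{*-1}(B\Pi)$ by $\alpha^*y = y + \sigma \cdot dy$. For example, in cohomotopy we have $d[X] = [X,c]$ for each finite $\Pi$-set $X$.

\begin{lemma}\label{lem:transfer}
With a suitable orientation of the circle, $2\pi^*\pi_!(y) = 2dy$ for all $y \in E^*(B\Pi)$.
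\end{lemma}

\begin{proof}
The pullback of $\pi$ along itself is the projection $\mathrm{pr} \colon S^1 \times B\Pi \to B\Pi$. So $\pi^*\pi_!(y) = \mathrm{pr}_!(\alpha^*y) = \eta y + dy$, and $2\eta=0$.
\end{proof}

\section{Smooth bundles and retractions}

This section carries out Step \circled{1}. Its first result is a case of the smooth index theorem, and involves no completion.

\begin{proposition}\label{prop:index}
Let $E \to B$ be a smooth bundle of compact manifolds homotopy equivalent to $S^{n-1}$, over a finite complex, and let $\xi$ be its stable spherical fibration. Then $[\bS^\xi] \in K(\bS)^0(B)$ lies in the image of the stable cohomotopy of $B$. Equivalently, $w \circ \xi$ is nullhomotopic.
\end{proposition}

\begin{proof}
By \cite[Theorem 8.5]{DWW03}, the $A$-theory Euler characteristic of a smooth bundle of compact manifolds is the image of its Becker--Gottlieb transfer under the unit map. After pushing forward to a point, this shows that the class $[\Sigma^\infty_+E] \in K(\bS)^0(B)$ of the fibrewise suspension spectrum comes from cohomotopy. By the definition of $\xi$ there is a fibrewise cofibre sequence $\Sigma^\infty_+E \to \bS \to \Sigma^n\bS^\xi$, so additivity gives $[\Sigma^\infty_+E] = 1 - (-1)^n[\bS^\xi]$.
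\end{proof}

We return to working $p$-adically, and write $h \colon Y \to \cH$ for the composition in Theorem \ref{thm:split}. We will only use that $h$ is induced by some nullhomotopy of $w \circ J$. This implies that its restriction along $SG = \Omega BSG \to Y$ is $\Omega w$. Recall that $\cH$ is connected.

\begin{proposition}\label{prop:lift}
Suppose that $h$ has a left homotopy inverse $r$. If $B$ is a connected complex and $\xi \colon B \to BSG$ is such that $w \circ \xi$ is nullhomotopic, then $\xi$ lifts along $J \colon W \to BSG$.
\end{proposition}

\begin{proof}
We may suppose that $\xi$ is based. Let $P$ be the space of triples consisting of $b \in B$, $v \in W$, and a path from $\xi(b)$ to $J(v)$. We must show that the fibration $P \to B$, with fibre $Y$, has a section.

Apply $w$ to the path, and close it up at its ends using the nullhomotopies of $w \circ \xi$ and $w \circ J$. This defines a map $\delta \colon P \to \cH$. On the fibre over the basepoint it is $h$ concatenated with a fixed loop, so is homotopic to $h$. Therefore the map $P \to B \times Y$ given by the projection and $r \circ \delta$ is an equivalence on fibres, and so an equivalence over $B$. Its target has a section.
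\end{proof}

\section{A logarithm on Burnside rings}

In this section we carry out Step \circled{2}. We first define the logarithm and state the formula for it, and then prove the formula.

\subsection{The statement}

As $\THH(\bS) = \bS$ with trivial $\bT$-action, the equivariant Dennis trace \cite{BHM93} is a map
\[\tr \colon K(\bS) \lra \bS^{h\bT} = F(B\bT_+,\bS).\]
Let $\Nm \colon \Sigma\Sigma^\infty B\bT_+ \to \bS^{h\bT}$ be the norm map, which is adjoint to the transfer of $1$ along the diagonal of $B\bT$. Let $\varphi \colon B\bT \to B(\bT/C_p)$ be the projection.

\begin{lemma}\label{lem:segalT}
The map $(\Nm,\varphi^*) \colon \Sigma\Sigma^\infty B\bT_+ \vee \bS^{h(\bT/C_p)} \to \bS^{h\bT}$ is a $p$-adic equivalence.
\end{lemma}

\begin{proof}
The cofibre of $\Nm$ is $\bS^{t\bT}$, which is $p$-adically equivalent to $(\bS^{tC_p})^{h(\bT/C_p)}$ by \cite[Lemma II.4.2]{NS18}. The map to this from $\bS^{h(\bT/C_p)}$ is induced by $\bS \to \bS^{tC_p}$, which is a $p$-adic equivalence by the Segal conjecture for $C_p$.
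\end{proof}

Let $\rho \colon \bS^{h\bT} \to \Sigma\Sigma^\infty B\bT_+$ be the resulting projection. Its target has trivial $\pi_0$, so $\rho \circ \tr$ factors over $\Wh$. Choosing a factorisation and looping, we get a map $\lambda \colon \cH \to Q_0(B\bT_+)$, and we set
\[\Lambda \coloneqq \lambda \circ \Omega w \colon SG \lra Q_0(B\bT_+), \qquad \ell \coloneqq \varepsilon \circ \Lambda \colon SG \lra Q_0S^0.\]
We write $\log \colon \bZ_p^\times \to \bQ_p$ for the $p$-adic logarithm, whose kernel is the torsion subgroup.

\begin{theorem}\label{thm:formula}
After possibly replacing $\lambda$ by its negative, the following holds for all $x \in [BH,SG]$, $K \leq H$, and $\chi \colon K \to \bT$:
\[n_{K,\chi}(\Lambda(x)) = \begin{cases}
\left(1-\tfrac1p\right)\log x_K & \text{if $\chi=1$,}\\[4pt]
\tfrac{1}{s}\left(\log x_{\ker\chi} - \log x_{\ker\chi^p}\right) & \text{if $\chi$ has order $s>1$.}
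\end{cases}\]
\end{theorem}

\begin{remark}
The operation $\ell$ is a relative of the integral logarithm of Oliver and Taylor \cite{Oli88}, and of Rezk's logarithm \cite{Rez06}. The expression $a^{-1}da$ in the proof is familiar from the trace of a unit in a discrete ring, see \cite{HM03}.
\end{remark}

\subsection{The trace of a spherical fibration}

Let $g$ be the connective spectrum with $\Omega^\infty g = SG$, the infinite loop structure being given by smash product. Let $u \in g^1(BSG)$ be the tautological class. For any space $Z$ write $q \colon Z \simeq Z \times E\bT \to Z \times B\bT$ for the evident principal $\bT$-bundle.

The following lemma holds before completion. On the basepoint of $B\bT$ it recovers the description of the trace as multiplication by $\eta$, due to B\"okstedt and Waldhausen \cite{BW87} and generalised by Schlichtkrull \cite{Sch04}.

\begin{lemma}\label{lem:trace}
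The map $BSG \times B\bT \to Q_1S^0 = SG$ adjoint to $\tr \circ j$ represents the class $\pm q_!(u) \in g^0(BSG \times B\bT)$.
\end{lemma}

\begin{proof}
The inclusion $SG \to \Omega^\infty\bS$ is adjoint to a map of $E_\infty$-rings $\bS[SG] \to \bS$, and $j$ is the assembly map $BSG \to \Omega^\infty K(\bS[SG])$ followed by the induced map. Under the equivalence $\THH(\bS[SG]) \simeq \Sigma^\infty_+LBSG$, the trace of the assembly map is the inclusion of the constant loops \cite{BHM93}. By naturality, $\tr \circ j$ is therefore given by the $\bT$-equivariant composition
\[BSG \lra LBSG \simeq B^{\mathrm{cyc}}SG \lra \Omega^\infty\THH(\bS) = \Omega^\infty\bS.\]
For an $E_\infty$-group the cyclic bar construction is the tensor with $\bT$. So $B^{\mathrm{cyc}}SG = \Omega^\infty(g \wedge \bT_+)$, and the last map is induced by $\bT \to *$.

The equivalence between the cyclic bar construction and the free loop space is natural for grouplike $E_1$-spaces and compatible with products. It therefore comes from a $\bT$-equivariant equivalence $g \wedge \bT_+ \simeq F(\bT_+,\Sigma g)$, natural in the connective spectrum $g$. Both sides preserve colimits in $g$, so this equivalence is determined by the case $g=\bS$. There it is an equivalence between free Borel $\bT$-spectra on one generator of degree $0$, so is unique up to sign. Hence it agrees up to sign with Atiyah duality for $\bT$, and the composition
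\[\Sigma g \lra F(\bT_+,\Sigma g) \simeq g \wedge \bT_+ \lra g\]
is up to sign the one which defines the transfer.
\end{proof}

\subsection{Determinants and norms}

Fix a power $m \geq p|H|$ of $p$, so that all characters of subgroups of $H$ take values in $C_m$, and let $\Pi = H \times C_m$ as before. For $\chi \colon K \to C_m$ let $L \leq \Pi$ be the graph of $\chi$, and for $y \in \widehat{A}(\Pi)$ set
\[\nu_{K,\chi}(y) \coloneqq \tfrac{1}{m}(y_L - y_{LC_p}).\]
If $y$ is a finite $\Pi$-set $X$, this is the number of free orbits in the $C_m$-set $X^L$.

\begin{lemma}\label{lem:det}
There is a homomorphism $\det_{K,\chi} \colon \pi^{-1}(B\Pi) \to \bZ/m$ such that
\begin{enumerate}[(i)]
\item it vanishes on classes pulled back from $B(\Pi/C_p)$,
\item $\det_{K,\chi}(dy) = \nu_{K,\chi}(y)$ for $y \in \widehat{A}(\Pi)$,
\item $\det_{K,\chi}(y \cdot v) = y_L \cdot \det_{K,\chi}(v)$ for $y \in \widehat{A}(\Pi)$ and $v \in \pi^{-1}(B\Pi)$.
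\end{enumerate}
\end{lemma}

\begin{proof}
For a finite $\Pi$-set $X$ let $F(X) \coloneqq X^L \setminus X^{LC_p}$. This is a free $C_m$-set, and we choose orbit representatives $e_i$. An automorphism $f$ of $X$ satisfies $f(e_i) = c^{b_i}e_{\tau(i)}$ for a permutation $\tau$ and some $b_i \in \bZ/m$, and we assign to it the sum $\sum_i b_i$. This does not depend on the representatives, and is additive under both composition and disjoint union. By \ref{S2} it defines a homomorphism $\det_{K,\chi}$.

If $C_p$ acts trivially on $X$ then $F(X)$ is empty, so (i) follows from \ref{S2} for $\Pi/C_p$. For $f=c$ each $b_i$ is $1$, which gives (ii). For (iii) we use that $[X'] \cdot [X,f] = [X' \times X, 1 \times f]$, and that
\[F(X' \times X) = \big((X')^L \times F(X)\big) \sqcup \big(F(X') \times X^{LC_p}\big).\]
On the first term take the representatives $(x',e_i)$. The map $1 \times f$ sends $(x',e_i)$ to $c^{b_i}(c^{-b_i}x',e_{\tau(i)})$, so this term contributes $|(X')^L| \sum_i b_i$. On the second term take the representatives $(e'_i,x)$, where the $e'_i$ are representatives for $F(X')$. These are permuted by $1 \times f$, so this term contributes zero.
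\end{proof}

Let $q' \colon BH \to B\Pi$ be the $m$-fold covering induced by $H \leq \Pi$, so that $q = \pi \circ q'$.

\begin{lemma}\label{lem:norm}
Let $x \in [BH,SG] = g^0(BH)$, and let $a \coloneqq q'_!(x) \in g^0(B\Pi) \subset \widehat{A}(\Pi)$ be its transfer in $g$-cohomology. If the image of a subgroup $M \leq \Pi$ in $C_m$ has order $s$, then
\[a_M = (x_{M \cap H})^{m/s}.\]
\end{lemma}

\begin{proof}
Both sides are homomorphisms in $x$ between finitely generated $\bZ_p$-modules, so are continuous. We may thus suppose that $x$ lies in the uncompleted Burnside ring. It is then represented by an $H$-map $f \colon S^V \to S^V$ of a representation sphere, with $x_K = \deg(f^K)$. Transfers in $g$-cohomology are given by smash products, so $a$ is represented by the $\Pi$-map $f^{\wedge m}$ of the sphere of $V \otimes \bR[C_m]$. The group $M$ acts on $C_m$ with $m/s$ orbits, each with stabiliser $M \cap H$. So on $M$-fixed points $f^{\wedge m}$ is the $(m/s)$-fold smash power of $f^{M \cap H}$.
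\end{proof}

\subsection{The proof of Theorem \ref{thm:formula}}

The element $x$ determines a map $S^1 \times BH \to BSG$. Composing with $\tr \circ j$ gives a class
\[1 + \sigma \cdot t(x) \in \pi^0(S^1 \times BH \times B\bT),\]
and by the definition of $\Lambda$ the class $t(x) \in \pi^{-1}(BH \times B\bT)$ differs from $\Nm(\Lambda(x))$ by an element in the image of $\varphi^*$. We will evaluate $2\det_{K,\chi}(\pi^*t(x))$ in two ways.

For the first, note that $\varphi \circ \pi$ factors through $B(\Pi/C_p)$, so by Lemma \ref{lem:det} (i) we may replace $t(x)$ by $\Nm(\Lambda(x))$. For a basis element $(K_0,\chi_0)$ of $\widehat{A}(H,\bT)$, the class $\Nm(K_0,\chi_0)$ is the transfer of $1$ along $BK_0 \to BH \times B\bT$. It therefore equals $\pi_![X]$, where $X$ is the quotient of $\Pi$ by the graph of $\chi_0$. The group $C_m$ acts freely on $X$ with quotient $H/K_0$. The orbit over $hK_0$ is fixed by the graph of $\chi$ precisely when $hK_0$ is counted by $n_{K,\chi}(K_0,\chi_0)$, so $\nu_{K,\chi}[X] = n_{K,\chi}(K_0,\chi_0)$. Lemmas \ref{lem:transfer} and \ref{lem:det} (ii) now give
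\begin{equation}\label{eq:first}
2\det\nolimits_{K,\chi}(\pi^*t(x)) \equiv 2n_{K,\chi}(\Lambda(x)) \pmod m.
\end{equation}

For the second, subtracting $1$ identifies $g^{-1}(Z) = [\Sigma Z_+,SG]_*$ with $\pi^{-1}(Z)$ for any space $Z$. This is an isomorphism of groups, as both group structures come from the suspension coordinate. Under it, Lemma \ref{lem:trace} says that
\[t(x) = \pm q_!(x) = \pm\pi_!(a),\]
with transfers formed in $g$-cohomology and $a$ as in Lemma \ref{lem:norm}. The sign is universal, and we absorb it into $\lambda$. The operator $d$ of $g$-cohomology sends $a$ to the class of
\[a^{-1} \cdot \alpha^*a = 1 + \sigma \cdot a^{-1}da,\]
where on the right $d$ is the operator of cohomotopy. Applying Lemma \ref{lem:transfer} to $E=g$ thus gives $2\pi^*t(x) = 2a^{-1}da$. By Lemma \ref{lem:det} (ii) and (iii), and \eqref{eq:first}, we obtain
\begin{equation}\label{eq:second}
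2n_{K,\chi}(\Lambda(x)) \equiv \frac{2}{m}\left(1 - \frac{a_{LC_p}}{a_L}\right) \pmod m.
\end{equation}

If $\chi=1$ then $L = K$ and $LC_p = K \times C_p$. If $\chi$ has order $s>1$ then $L$ and $LC_p$ both have image $C_s$ in $C_m$, and they meet $H$ in $\ker\chi$ and $\ker\chi^p$ respectively. So Lemma \ref{lem:norm} gives
\[\frac{a_{LC_p}}{a_L} = \begin{cases} (x_K)^{m/p-m} & \text{if $\chi=1$,}\\ (x_{\ker\chi^p}/x_{\ker\chi})^{m/s} & \text{if $\chi$ has order $s>1$.}\end{cases}\]
For any $z \in 1+p\bZ_p$ the sequence $(z^{p^i}-1)/p^i$ converges to $\log z$. The left-hand side of \eqref{eq:second} does not depend on $m$, so letting $m$ run through the powers of $p$ proves the theorem.\qed

\section{The cokernel of $J$}

We now carry out Step \circled{3}. By Lemma \ref{lem:C} (i) the composition
\[C \lra SG \xrightarrow{1+\ell} SG \lra J_\otimes\]
is nullhomotopic, so the restriction of $1+\ell$ to $C$ lifts to a map $\theta \colon C \to C$. The aim of this section is to prove the following.

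\begin{theorem}\label{thm:theta}
The map $\theta$ is an equivalence.
\end{theorem}

\subsection{Maps from classifying spaces}

As $C$ is a retract of $SG$, we may regard $U(H) \coloneqq [BH,C]$ as a subgroup of $[BH,SG]$. Let $\mathcal{N}$ be the set of conjugacy classes of non-cyclic subgroups of $H$.

\begin{lemma}\label{lem:U}
Every $x \in U(H)$ has $x_K=1$ for all cyclic $K \leq H$. The remaining marks identify $U(H)$ with a torsion-free open subgroup of $(\bZ_p^\times)^{\mathcal{N}}$.
\end{lemma}

\begin{proof}
Let $U'(H)$ be the kernel of $[BH,SG] \to [BH,BO_\otimes]$. By Theorem \ref{thm:cokJ} (i) and the completion theorem \cite{AS69}, this map sends $x$ to its permutation representation in $RO(H) \otimes \bZ_p$, whose character at $z \in H$ is $x_{\langle z \rangle}$. So $U'(H)$ consists of those $x$ whose marks at cyclic subgroups are $1$. It is an open subgroup of $(\bZ_p^\times)^{\mathcal{N}}$, because $\widehat{A}(H)$ has finite index in $\prod_{(K)}\bZ_p$.

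The fibre sequences of Theorem \ref{thm:cokJ} show that $U(H) \leq U'(H)$, and that the quotient is a subquotient of $[BH,\mathrm{Spin}]$. The latter is finite, since $KO^{-1}(BH)$ is finite by \cite{AS69}. So $U(H)$ has finite index in $U'(H)$, and hence is open.

All marks of elements of $U(H)$ lie in $1+p\bZ_p$, so there is no torsion if $p$ is odd. Let $p=2$ and suppose that $x \in U(H)$ is a non-trivial torsion element, so that its marks are $\pm1$. Restricting to a minimal subgroup at which the mark is $-1$, we may assume that $x_H=-1$ and that $x_K=1$ for all $K \neq H$. Let $\Phi$ be the Frattini subgroup of $H$ and $V \coloneqq \bR[H/\Phi]$. Then $\dim V^K = [H:K\Phi]$, which is $1$ if $K=H$ and is even otherwise. So $x$ has the same marks as the self-map of $S^V$ induced by $-\mathrm{id}_V$, and is therefore represented by it. As this map is linear, $x$ lifts to $[BH,SO]$ and has trivial image in $[BH,G/O]$. But $C$ is a retract of $G/O$, so $x=1$, a contradiction.
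\end{proof}

The last paragraph proves a special case of Tornehave's theorem that all units in the Burnside ring of a $2$-group come from representations, see \cite{Yal05}.

\subsection{The proof of Theorem \ref{thm:theta}}

We first show that $\theta_* \colon U(H) \to U(H)$ is surjective for every $H$. By \eqref{eq:sum} and Theorem \ref{thm:formula},
\[\ell(x)_K = \left(1-\tfrac1p\right)\log x_K + \sum_{\chi \neq 1} \frac{\log x_{\ker\chi} - \log x_{\ker\chi^p}}{\operatorname{ord}(\chi)}.\]
Only subgroups of $K$ appear on the right. In the sum, $K$ itself appears once for each character of order $p$. Writing $|\mathrm{Hom}(K,C_p)| = p^n$, the coefficient of $\log x_K$ is thus
\[1 - \frac1p - \frac{p^n-1}{p} = 1-p^{n-1}.\]
If $K$ is not cyclic then $n \geq 2$, by the Burnside basis theorem, and this coefficient is a $p$-adic unit. In the coordinates of Lemma \ref{lem:U} we therefore have
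\[\theta_*(x) = 1 + T(\log x),\]
where $\log$ is applied to each coordinate and $T$ is a linear endomorphism of $\bQ_p^{\mathcal{N}}$ which is triangular with units on the diagonal.

Give $\bQ_p^{\mathcal{N}}$ its additive Haar measure. This is preserved by translations, and by $T$ since $\det T \in \bZ_p^\times$. The logarithm sends each coset of $1+p^2\bZ_p$ in $\bZ_p^\times$ isometrically onto a ball of the same radius, and it is injective on $U(H)$ because this group is torsion-free. It follows that $\theta_*(U(H))$ is a compact open subset of $U(H)$ having the same measure as $U(H)$. Its complement is open and has measure zero, so is empty.

We have shown that every map $BH \to C$ factors through $\theta$ up to homotopy. By Lemma \ref{lem:C} (iii), $\theta$ is then surjective on $H_*(C;\bF_p)$, and so bijective as these groups are degreewise finite. Since $C$ is simply-connected and $p$-complete, $\theta$ is an equivalence.\qed

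\section{The $K$-theory factor}

Step \circled{4} consists of the following statement.

\begin{proposition}\label{prop:W}
There is a map $r_W \colon \cH \to W$ such that the composition
\[W \lra Y \overset{h}\lra \cH \overset{r_W}\lra W\]
is an equivalence.
\end{proposition}

\subsection{Self-maps of $W$}

The next lemma is well known, and we include a proof for completeness.

\begin{lemma}\label{lem:atomic}
A map $f \colon W \to W$ which is non-zero on $H^{2p-2}(W;\bF_p)$ is an equivalence.
\end{lemma}

\begin{proof}
The indecomposables of $H^*(W;\bF_p)$ have a basis $z_N$, indexed by the integers $N \geq 1$ with $N \equiv -1 \pmod{p-1}$. Here $z_N$ is the Stiefel--Whitney class $w_{N+1}$ if $p=2$. If $p$ is odd it is the Chern class $c_{N+1}$, where we regard $W$ as a factor of $BU$. Writing $P^i = \mathrm{Sq}^i$ if $p=2$, the Wu formula modulo decomposables reads
\[P^iz_N = \tbinom{N}{i}z_{N+i(p-1)}.\]
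The $z_N$ lie in distinct degrees, so $f^*z_N = b_Nz_N$ for some $b_N \in \bF_p$. Taking $i=N$ shows that $b_{pN}=b_N$, and taking $i=1$ shows that $b_{N+p-1}=b_N$ if $p \nmid N$.

Given $N \geq p$, let $N'$ be the first multiple of $p$ among $N, N+(p-1), N+2(p-1), \ldots$. Then $b_N = b_{N'} = b_{N'/p}$, and $N'/p \leq (N+(p-1)^2)/p < N$. There is just one index less than $p$, and it belongs to the class of degree $2p-2$. By induction all $b_N$ are non-zero. So $f^*$ is surjective, hence bijective, and $f$ is an equivalence.
\end{proof}

\subsection{The proof of Proposition \ref{prop:W}}

Suppose first that $p=2$. Rognes \cite{Rog02} constructs a $9$-connected map of $2$-complete spectra $\Wh \to \Sigma g/o_\oplus$, where the underlying space of $g/o_\oplus$ is equivalent to $G/O$. Looping this and projecting to the factor $BSO$ of $G/O$ gives a map $r_W \colon \cH \to BSO$ which is an isomorphism on $\pi_2$. The map $\hw$ is an isomorphism on $\pi_2$ by \cite{BW87}; this does not depend on the choice of nullhomotopy, as $\pi_2(G) \to \pi_2(G/O)$ is an isomorphism. Finally, $\gamma$ is an isomorphism on $\pi_2$ because $C$ is $2$-connected. So Lemma \ref{lem:atomic} applies.

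Now suppose that $p$ is odd, and define $r_W$ to be
\[\cH \overset{\lambda}\lra Q_0(B\bT_+) \lra BU \lra W,\]
where the middle map is the infinite loop map determined by the tautological line bundle, and the last is the projection. By Lemma \ref{lem:C} (ii) and the connectivity of $C$, the map $W \to Y$ is an isomorphism on $H^{2p-2}(-;\bF_p)$. By Lemma \ref{lem:atomic} it thus suffices to find a map $x \colon BC_p \to SG$ such that $r_W \circ \Omega w \circ x$ is non-zero on this group.

Take $x = (1+p) - [C_p] \in \widehat{A}(C_p)$, which has marks $x_1=1$ and $x_{C_p}=1+p$, and set $b \coloneqq -\tfrac1p\log(1+p) \in \bZ_p^\times$. By Theorem \ref{thm:formula}, on $\Lambda(x)$ the function $n_{C_p,\chi}$ takes the value $b$ for $\chi \neq 1$ and $-(p-1)b$ for $\chi=1$, while $n_{1,1}$ takes the value $0$. These values determine $\Lambda(x)$, which is
\[\Lambda(x) = b\sum_{\chi \neq 1}\big((C_p,\chi) - (C_p,1)\big).\]
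Its image in $[BC_p,BU]$ is $b\sum_{\chi \neq 1}(\chi-1)$. This has total Chern class $(1-e^{p-1})^b$ modulo $p$, where $e$ generates $H^2(BC_p;\bF_p)$. So $c_1,\ldots,c_{p-2}$ vanish on it and $c_{p-1}$ does not. The generator of $H^{2p-2}(W;\bF_p)$ pulls back to a non-zero multiple of $c_{p-1}$ modulo decomposables on $BU$, so its pullback to $BC_p$ is non-zero.\qed

\section{The proofs of Theorems \ref{thm:linear} and \ref{thm:split}, and Corollary \ref{cor:classes}}\label{sec:proofs}

It remains to combine the four steps. We start with the splitting theorem.

\begin{proof}[Proof of Theorem \ref{thm:split}]
Let $r_C$ be the composition
\[\cH \xrightarrow{\varepsilon \circ \lambda} Q_0S^0 \overset{+1}\lra SG \lra C,\]
ending with a retraction. The composition of $C \to SG \to Y$ with $r_C \circ h$ is then homotopic to $\theta$. Consider the map
\[(r_W,r_C) \circ h \colon Y \lra W \times C.\]
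By Lemma \ref{lem:C} (ii), its effect on homotopy groups is an endomorphism of $\pi_*(W) \oplus \pi_*(C)$. The diagonal entries are isomorphisms, by Proposition \ref{prop:W} and Theorem \ref{thm:theta}. The entry $\pi_*(C) \to \pi_*(W)$ is zero, by Lemma \ref{lem:C} (i). So this map is an equivalence, and $h$ has a left homotopy inverse.
\end{proof}

From here on spaces are no longer implicitly completed.

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We may suppose that $B$ is connected. The implications (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) are clear, and (iii) $\Rightarrow$ (iv) is Proposition \ref{prop:index}.

Suppose that $\xi$ satisfies (iv), that is, $[\bS^\xi]$ lies in the image of cohomotopy in $K(\bS)^0(B)$. This image is a subring, and $[\bS^{\xi+\xi'}] = [\bS^\xi] \cdot [\bS^{\xi'}]$. As linear fibrations satisfy (iv), adding one to $\xi$ preserves (iv), and it does not affect (i). Adding the line bundle with class $w_1(\xi)$, we may therefore suppose that $\xi \in [B,BSG]$.

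The groups $[B,BSO]$ and $[B,BSG]$ are finitely generated, so completing the targets at $p$ has the effect of tensoring them with $\bZ_p$. By Theorem \ref{thm:split} and Proposition \ref{prop:lift}, the image of $\xi$ in $[B,BSG] \otimes \bZ_p$ lifts to $[B,BSO] \otimes \bZ_p$ for every prime $p$. So the class of $\xi$ in the cokernel of $J \colon [B,BSO] \to [B,BSG]$ vanishes after tensoring with each $\bZ_p$, and hence is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
By Theorem \ref{thm:linear} the map $B\Diff(S^d) \to B(G/O)$ is null on every finite complex mapping to its source. It is therefore zero on reduced homology, and dually on reduced cohomology, with coefficients in a field. For the second claim, Stiefel--Whitney classes depend only on the stable spherical fibration. So the vector bundle provided by Theorem \ref{thm:linear} admits a spin structure, and hence has a Thom class in real $K$-theory.
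\end{proof}

\begin{thebibliography}{AACK25}

\bibitem[AACK25]{AACK25}
M.~Abouzaid, D.~\'Alvarez-Gavela, S.~Courte, and T.~Kragh, \emph{Normal invariant of nearby Lagrangians via twisted derivative}, preprint, 2025.

\bibitem[ABK72]{ABK72}
P.~L. Antonelli, D.~Burghelea, and P.~J. Kahn, \emph{The non-finite homotopy type of some diffeomorphism groups}, Topology \textbf{11} (1972), 1--49.

\bibitem[Ada69]{Ada69}
J.~F. Adams, \emph{Lectures on generalised cohomology}, Lecture Notes in Math., vol.~99, Springer, 1969, pp.~1--138.

\bibitem[AS69]{AS69}
M.~F. Atiyah and G.~B. Segal, \emph{Equivariant $K$-theory and completion}, J. Differential Geometry \textbf{3} (1969), 1--18.

\bibitem[BG75]{BG75}
J.~C. Becker and D.~H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology \textbf{14} (1975), 1--12.

\bibitem[BHM93]{BHM93}
M.~B\"okstedt, W.~C. Hsiang, and I.~Madsen, \emph{The cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math. \textbf{111} (1993), 465--539.

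\bibitem[BM19]{BM19}
A.~J. Blumberg and M.~A. Mandell, \emph{The homotopy groups of the algebraic $K$-theory of the sphere spectrum}, Geom. Topol. \textbf{23} (2019), 101--134.

\bibitem[B\"ok84]{Bok84}
M.~B\"okstedt, \emph{The rational homotopy type of $\Omega\mathrm{Wh}^{\mathrm{Diff}}(*)$}, Algebraic topology, Aarhus 1982, Lecture Notes in Math., vol.~1051, Springer, 1984, pp.~25--37.

\bibitem[BP72]{BP72}
M.~Barratt and S.~Priddy, \emph{On the homology of non-connected monoids and their associated groups}, Comment. Math. Helv. \textbf{47} (1972), 1--14.

\bibitem[BW87]{BW87}
M.~B\"okstedt and F.~Waldhausen, \emph{The map $BSG \to A(*) \to QS^0$}, Algebraic topology and algebraic $K$-theory, Ann. of Math. Stud., vol.~113, Princeton Univ. Press, 1987, pp.~418--431.

\bibitem[Car84]{Car84}
G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. (2) \textbf{120} (1984), 189--224.

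\bibitem[DWW03]{DWW03}
W.~Dwyer, M.~Weiss, and B.~Williams, \emph{A parametrized index theorem for the algebraic $K$-theory Euler class}, Acta Math. \textbf{190} (2003), 1--104.

\bibitem[FH78]{FH78}
F.~T. Farrell and W.~C. Hsiang, \emph{On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds}, Proc. Sympos. Pure Math., vol.~32, Part 1, Amer. Math. Soc., 1978, pp.~325--337.

\bibitem[GS65]{GS65}
S.~Gitler and J.~D. Stasheff, \emph{The first exotic class of $BF$}, Topology \textbf{4} (1965), 257--266.

\bibitem[Hat83]{Hat83}
A.~E. Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^3) \simeq O(4)$}, Ann. of Math. (2) \textbf{117} (1983), 553--607.

\bibitem[HM03]{HM03}
L.~Hesselholt and I.~Madsen, \emph{On the $K$-theory of local fields}, Ann. of Math. (2) \textbf{158} (2003), 1--113.

\bibitem[HS78]{HS78}
L.~Hodgkin and V.~Snaith, \emph{The $K$-theory of some more well-known spaces}, Illinois J. Math. \textbf{22} (1978), 270--278.

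\bibitem[May77]{May77}
J.~P. May, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, with contributions by F.~Quinn, N.~Ray, and J.~Tornehave, Lecture Notes in Math., vol.~577, Springer, 1977.

\bibitem[MM79]{MM79}
I.~Madsen and R.~J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Stud., vol.~92, Princeton Univ. Press, 1979.

\bibitem[MSZ89]{MSZ89}
J.~P. May, V.~P. Snaith, and P.~Zelewski, \emph{A further generalization of the Segal conjecture}, Quart. J. Math. Oxford (2) \textbf{40} (1989), 457--473.

\bibitem[NS18]{NS18}
T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018), 203--409.

\bibitem[Oli88]{Oli88}
R.~Oliver, \emph{Whitehead groups of finite groups}, London Math. Soc. Lecture Note Ser., vol.~132, Cambridge Univ. Press, 1988.

\bibitem[Rez06]{Rez06}
C.~Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. \textbf{19} (2006), 969--1014.

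\bibitem[Rog02]{Rog02}
J.~Rognes, \emph{Two-primary algebraic $K$-theory of pointed spaces}, Topology \textbf{41} (2002), 873--926.

\bibitem[Rog03]{Rog03}
J.~Rognes, \emph{The smooth Whitehead spectrum of a point at odd regular primes}, Geom. Topol. \textbf{7} (2003), 155--184.

\bibitem[Sch04]{Sch04}
C.~Schlichtkrull, \emph{Units of ring spectra and their traces in $K$-theory}, Geom. Topol. \textbf{8} (2004), 645--673.

\bibitem[Seg71]{Seg71}
G.~B. Segal, \emph{Equivariant stable homotopy theory}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 2, Gauthier-Villars, 1971, pp.~59--63.

\bibitem[tD79]{tD79}
T.~tom Dieck, \emph{Transformation groups and representation theory}, Lecture Notes in Math., vol.~766, Springer, 1979.

\bibitem[Wal82]{Wal82}
F.~Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, Current trends in algebraic topology, Part 1, CMS Conf. Proc., vol.~2, Amer. Math. Soc., 1982, pp.~141--184.

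\bibitem[WJR13]{WJR13}
F.~Waldhausen, B.~Jahren, and J.~Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Stud., vol.~186, Princeton Univ. Press, 2013.

\bibitem[Yal05]{Yal05}
E.~Yal\c{c}\i n, \emph{An induction theorem for the unit groups of Burnside rings of $2$-groups}, J. Algebra \textbf{289} (2005), 105--127.

\end{thebibliography}

\end{document}
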